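\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title[Isoperimetry in every codimension]{Dimension-Free Isoperimetric Inequalities in Every Codimension for Log-Concave and Anisotropic Gaussian Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
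We prove that the isoperimetric profile of a log-concave measure controls the filling of small cycles in every codimension, with integer or mod $p$ coefficients and with an asymptotically sharp constant. Consequently, the Kannan--Lov\'asz--Simonovits inequality holds for small cycles with a constant independent of both the dimension and the codimension. Some smallness assumption is necessary for this. We also treat cycles of arbitrary mass. For uniformly log-concave measures we find the sharp filling constant, and for the anisotropic Gaussian measure we show that the constant in codimension $k$ is determined, within a factor $\sqrt{\pi}$, by the $k$-th eigenvalue of the defining matrix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical isoperimetric inequality has a counterpart in every codimension. Federer--Fleming \cite{FF} showed that a compactly supported $m$-cycle $T$ in $\R^n$, $m\ge1$, bounds a chain $S$ with $\M(S)\le C\,\M(T)^{(m+1)/m}$, where $\M$ denotes mass. Almgren \cite{Alm} proved that round spheres are extremal. In particular, the constant does not depend on the ambient dimension.

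Now replace volume by a {\bf log-concave} probability measure $\mu=e^{-W}dx$, where $W$ is a convex function on an open convex set $\Omega\subset\R^n$. The {\bf isoperimetric profile} and the {\bf Cheeger constant} of $\mu$ are
$$I_\mu(s)=\inf\{\mu^+(E):\mu(E)=s\},\qquad h_\mu=\inf_{0<s<1}\frac{I_\mu(s)}{\min(s,1-s)}.$$
Here $\mu^+(E)=\liminf_{\delta\to0^+}(\mu(E_\delta)-\mu(E))/\delta$, and $E_\delta$ is the closed $\delta$-neighborhood of the Borel set $E$. A basic example is the {\bf anisotropic Gaussian measure}
$$\gamma_A=\frac{\sqrt{\det A}}{(2\pi)^{n/2}}\,e^{-\langle Ax,x\rangle/2}\,dx,$$
where $A$ is symmetric with eigenvalues $0<a_1\le\dots\le a_n$. Writing $\phi$ for the standard normal distribution function, we have
\begin{equation}\label{gaussprofile}
I_{\gamma_A}(s)=\sqrt{a_1}\,\phi'(\phi^{-1}(s)),\qquad h_{\gamma_A}=\sqrt{2a_1/\pi}.
\end{equation}
The lower bound is a case of the Bakry--Ledoux inequality \cite{BL}, and Yeh \cite{Yeh} determined all the minimizers. (The perimeter in \cite{Yeh} carries an extra factor $\sqrt{2\pi}$.) Kannan--Lov\'asz--Simonovits \cite{KLS} conjectured that $h_\mu$ is bounded below by a universal constant whenever $\mu$ is {\bf isotropic}, that is, centered with identity covariance. This is now a theorem; see Bizeul--Klartag--Lehec \cite{BKL} and also \cite{BK}.

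These weighted inequalities all concern hypersurfaces. We ask what they imply for a cycle $T$ of codimension $k$ in $\Omega$, with coefficients in $\Z$ or $\Z/p\Z$. The cycle may run out to $\partial\Omega$ or to infinity (see Section \ref{background}). Its {\bf weighted mass} and {\bf filling volume} are
$$\M_\mu(T)=\int_\Omega e^{-W}d\|T\|,\qquad \Fill_\mu(T)=\inf\{\M_\mu(S):\partial S=T\text{ in }\Omega\}.$$
If $k=1$ and $T=\partial E$, these are the weighted perimeter of $E$ and $\min(\mu(E),1-\mu(E))$. Linear inequalities between the two quantities are Gromov's notion of higher dimensional expansion \cite{Gro}. They are closely tied to waist inequalities, which Klartag \cite{Kla} studied for convex bodies. In general spaces, expansion in codimension one does not imply expansion in higher codimension. Our first result says that under log-concavity it does, for all cycles below an explicit mass.

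\begin{theorem}\label{main}
Let $\mu$ be a log-concave probability measure on $\R^n$ and let $1\le k\le n$. Let $s\in(0,1)$, let $0<\ep<a\le I_\mu(s)/s$, and put $R=k/(a-\ep)$. Then every cycle $T$ of codimension $k$ with
\begin{equation}\label{small}
\M_\mu(T)<\frac{s}{\omega_kR^ke^{\ep R}}
\end{equation}
satisfies
$$\M_\mu(T)\ge \ep\,\Fill_\mu(T).$$
Here $\omega_k$ is the volume of the unit ball of $\R^k$.
\end{theorem}

The dimension $n$ does not appear in the estimate, and $\ep$ can be arbitrarily close to the codimension one ratio $I_\mu(s)/s$. Every isoperimetric inequality for sets therefore yields one for cycles. Our second result collects three cases.

\begin{theorem}\label{KLScodim}
Let $\mu$ be a log-concave probability measure on $\R^n$ and let $T\ne0$ be a cycle of codimension $k$.
\begin{enumerate}
\item If $\M_\mu(T)\le\big(h_\mu/(45\sqrt k)\big)^k$, then
$$\Fill_\mu(T)\le\frac{2}{h_\mu}\,\M_\mu(T).$$
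In particular, there are universal constants $c,C>0$ such that, for every isotropic $\mu$ and all $n$ and $k$,
$$\M_\mu(T)\le(c/\sqrt k)^k\implies \Fill_\mu(T)\le C\,\M_\mu(T).$$
\item Suppose that $I_\mu(s)\ge b\,s\sqrt{\log(1/s)}$ for some $b>0$ and all $s\le1/2$. If $\M_\mu(T)\le(b/200)^k$, then
$$\Fill_\mu(T)\le\frac{4\,\M_\mu(T)}{b\sqrt{\log\big(b^k/\M_\mu(T)\big)}}.$$
\item Let $\mu=\gamma_A$ and $\sigma=a_1^{-k/2}\M_{\gamma_A}(T)$. As $\sigma\to0$ with $k$ fixed, uniformly in $n$ and $A$,
$$\Fill_{\gamma_A}(T)\le(1+o(1))\frac{\M_{\gamma_A}(T)}{\sqrt{2a_1\log(1/\sigma)}}.$$
This is asymptotically sharp for every $A$ and every $k$.
\end{enumerate}
\end{theorem}

The hypothesis of (2) holds with $b=c/\alpha$ for every centered log-concave measure whose linear functionals are subgaussian with parameter $\alpha$. This follows from the logarithmic Sobolev inequality of \cite{OAI} together with \cite{Led,Mil2}. A restriction on the mass is needed in both (1) and (2): there are isotropic subgaussian measures and cycles with $\M_\mu(T)\le2^{-k}$ and $\Fill_\mu(T)\ge\sqrt k\,\M_\mu(T)$ (see Example \ref{planes}). Thus the threshold in (2) has the optimal form.

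For cycles of arbitrary mass, define the {\bf filling constant} $K_k(\mu)$ as the least $K$ such that $\Fill_\mu(T)\le K\,\M_\mu(T)$ for all cycles of codimension $k$. Formula \eqref{gaussprofile} sees only the bottom eigenvalue of $A$. Our last result shows that the higher codimensions see the rest of the spectrum.

\begin{theorem}\label{spectrum}
Let $1\le k\le n$.
\begin{enumerate}
\item If $W(x)-\lambda|x|^2/2$ is convex for some $\lambda>0$, then $K_k(\mu)\le\sqrt{\pi/(2\lambda)}$. Equality holds for $\gamma_A$ whenever $a_1=a_k=\lambda$.
\item For every symmetric positive definite matrix $A$,
$$\sqrt{\frac{\pi}{2a_k}}\le K_k(\gamma_A)\le\frac{\pi}{\sqrt{2a_k}}.$$
\end{enumerate}
\end{theorem}

Two questions about general isotropic log-concave measures are not settled here. We do not know whether $(c/\sqrt k)^k$ can be replaced by $c^k$ in Theorem \ref{KLScodim}(1), nor whether $K_k(\mu)$ is bounded in terms of $k$ alone.

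The proof of Theorem \ref{main} begins as Almgren's does: a cycle with no cheap filling produces a nonzero cycle whose weighted mean curvature is at most $\ep$. An estimate of Heintze--Karcher type \cite{HK} shows that the measure of its $r$-neighborhood grows at logarithmic rate at most $k/r+\ep$. The isoperimetric inequality for {\it sets} forbids such slow growth when $r>R$ and the measure equals $s$. Hence the $R$-neighborhood already has measure $s$, and the cycle cannot be small. Fr\k{a}czyk--Lowe \cite{FL} played the growth of minimal submanifolds against a spectral gap in locally symmetric spaces. Expansion of small cochains is the main step in the work of Evra--Kaufman \cite{EK} on simplicial complexes. Theorem \ref{spectrum} is proved by averaging over random homotopies, as in \cite{FF,Gro}. Our homotopies are built from the heat flow map of Kim--Milman \cite{KM}, and for the standard Gaussian they reduce to the Maurey--Pisier rotation \cite{Pis}.

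Section \ref{background} fixes notation, states the results that we quote, and proves an approximation lemma. Section \ref{tubes} contains the tube estimate. Theorems \ref{main} and \ref{KLScodim} are proved in Section \ref{isoperimetric}, and Theorem \ref{spectrum} in Section \ref{gaussian}.

\section{Background and Notation}\label{background}

\subsection{Chains of locally finite mass}

The coefficient group is $\Z$ or $\Z/p\Z$, $p\ge2$, and is fixed throughout. We write $\rho=e^{-W}$ and $m=n-k$.

A {\bf chain} in an open set $\Omega$ is a locally integral current in $\Omega$, or a locally integral current mod $p$. So it is rectifiable, and both it and its boundary have locally finite mass in $\Omega$. The mass measure $\|T\|$ of an $m$-chain is $\cH^m$ restricted to a rectifiable set, times an integer multiplicity that is at least one. A {\bf cycle of codimension $k$} is an $m$-chain with $\partial T=0$ in $\Omega$. Every $0$-chain is a cycle.

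We use slicing, the area formula and the homotopy formula, as well as the following {\bf compactness theorem}. A sequence of chains with locally uniformly bounded masses and boundary masses has a subsequence converging to a chain in the local flat topology. Under this convergence $\partial$ is continuous, and $T\mapsto\int f\,d\|T\|$ is lower semicontinuous for continuous $f\ge0$. See \cite{Fed}, Chapter 4 (4.2.26 for mod $p$), and \cite{Sim}, Sections 26--28.

\subsection{Important background results}

\begin{theorem}[\cite{Mil}, Theorem 1.8]\label{concave}
If $\mu$ is log-concave, then $I_\mu$ is concave, and hence continuous, on $(0,1)$.
\end{theorem}

\begin{theorem}[\cite{BKL}, Theorem 1.1]\label{KLS}
There is a universal $c_0>0$ such that $h_\mu\ge c_0$ for every isotropic log-concave measure $\mu$ in every dimension.
\end{theorem}

The formulations of Theorem \ref{KLS} by the Cheeger constant and by the Poincar\'e constant are equivalent by \cite{Led,Mil}.

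\begin{theorem}[Minkowski content (\cite{AFP}, Theorem 2.104)]\label{minkowski}
Let $Y\subset\R^n$ be compact and countably $\cH^m$-rectifiable. Suppose that there are $\kappa>0$ and a Radon measure $\nu\ll\cH^m$ with $\nu(B(y,r))\ge\kappa r^m$ for all $y\in Y$ and $0<r<1$. Then $|Y_r|/(\omega_kr^k)\to\cH^m(Y)$ as $r\to0^+$.
\end{theorem}

\begin{theorem}[Harg\'e \cite{Har}]\label{harge}
Let $\nu=e^{-U}dx$ be a probability measure on a Euclidean space, with mean $\bar g$ and $\nabla^2U\succeq c^{-2}I$. If $f$ is convex and $G$ is a standard Gaussian vector, then $\int f(g-\bar g)\,d\nu(g)\le\E f(cG)$.
\end{theorem}

We also use Alexandrov's theorem (\cite{Vil}, Theorem 14.25): at almost every point, a convex function has a second order Taylor expansion and its gradient is differentiable, with the same Hessian.

\subsection{Approximation of the measure and the cycle}

We call $\mu$ {\bf smooth} if $\Omega=\R^n$ and $W\in C^\infty(\R^n)$.

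\begin{lemma}\label{approximation}
Suppose that $W-\lambda|x|^2/2$ is convex for some $\lambda\ge0$, and let $T$ be a cycle with $\M_\mu(T)<\infty$. There are smooth probability measures $\mu_j=e^{-W_j}dx$ with $\lambda I\preceq\nabla^2W_j\preceq\Lambda_jI$, $\Lambda_j<\infty$, and cycles $T_j$ in $\R^n$, such that $\mu_j\to\mu$ in total variation and
$$\limsup_{j\to\infty}\M_{\mu_j}(T_j)\le\M_\mu(T),\qquad \Fill_\mu(T)\le\liminf_{j\to\infty}\Fill_{\mu_j}(T_j).$$
\end{lemma}

\begin{proof}
Assume that $0\in\Omega$. By slicing with gauge functions, we can choose convex bodies $K_j\subset\Omega$, whose interiors contain $0$ and increase to $\Omega$, such that $T\llcorner K_j$ is a chain with boundary $C_j$ supported in $\partial K_j$. Let $\Gamma_j$ be the image of $[1,\infty)\times C_j$ under $(t,x)\mapsto tx$, with $\Gamma_j=0$ if $m=0$. Then $\partial\Gamma_j=-C_j$, so $T_j=T\llcorner K_j+\Gamma_j$ is a cycle in $\R^n$. Moreover, $\|\Gamma_j\|(K_j)=0$ and $\|\Gamma_j\|(B(0,r))$ grows polynomially in $r$.

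Put $U=W-\lambda|x|^2/2$ and
$$U_{j,l}(x)=\min_{z\in K_j}\big(U(z)+l|x-z|\big).$$
This function is convex and $l$-Lipschitz. It equals $U$ on $K_j$ for large $l$, and it is at least $\min_{K_j}U+l\dist(x,K_j)$. By dominated convergence, $\exp(-U_{j,l}-\lambda|x|^2/2)$ tends to $\rho\chi_{K_j}$ in both $L^1(dx)$ and $L^1(\|T_j\|)$ as $l\to\infty$. Mollifying $U_{j,l}$ changes it uniformly as little as we wish and gives a smooth convex function with bounded Hessian. Taking $l$ large and normalizing, we obtain $\mu_j$ with $\limsup\M_{\mu_j}(T_j)\le\M_\mu(T)$ and $e^{-W_j}\to\rho$ in $L^1(\R^n)$ and locally uniformly in $\Omega$.

Finally, suppose that $\partial S_j=T_j$ and that $\M_{\mu_j}(S_j)$ converges along a subsequence to a finite limit. Every compact subset of $\Omega$ has a neighborhood on which $T_j=T$ for large $j$. By compactness, a further subsequence of $S_j$ converges in $\Omega$ to a chain $S$ with $\partial S=T$, and $\M_\mu(S)$ is at most that limit.
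\end{proof}

\section{Growth of Tubes around Almost Minimizing Cycles}\label{tubes}

In this section $\mu$ is smooth and log-concave, and $\ep>0$. A cycle $Z$ with $\M_\mu(Z)<\infty$ is {\bf $\ep$-minimizing} if
$$\M_\mu(Z)\le\M_\mu(Z+\partial S')+\ep\,\M_\mu(S')\qquad\text{for every chain }S'.$$

\subsection{Existence and a maximum principle}

\begin{lemma}\label{existence}
Every cycle $T$ with $\M_\mu(T)<\infty$ can be written as $T=Z+\partial S$, where $Z$ is $\ep$-minimizing and $\M_\mu(Z)+\ep\,\M_\mu(S)\le\M_\mu(T)$.
\end{lemma}

\begin{proof}
Minimize $\M_\mu(T-\partial S)+\ep\,\M_\mu(S)$ over all chains $S$. The value at $S=0$ is $\M_\mu(T)$. Since $\rho$ is positive and continuous, a minimizing sequence has locally bounded masses and boundary masses, so a minimizer $S$ exists. Put $Z=T-\partial S$ and compare $S$ with $S-S'$.
\end{proof}

For the rest of the section, $Z\neq0$ is an $\ep$-minimizing cycle of codimension $k$, and
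$$\Sigma=\spt\|Z\|,\qquad d=\dist(\cdot,\Sigma).$$
Let $X\in C_c^\infty(\R^n;\R^n)$ and $f_t(x)=x+tX(x)$ with $t>0$ small. The homotopy formula gives a chain $S_t$ with $\partial S_t=(f_t)_\#Z-Z$ and $\M_\mu(S_t)\le t\int|X|\rho\,d\|Z\|+o(t)$. We use $S_t$ as a competitor and expand $\M_\mu((f_t)_\#Z)$ by the area formula. This yields
\begin{equation}\label{variation}
\int\big(\dv_ZX-\langle\nabla W,X\rangle+\ep|X|\big)\rho\,d\|Z\|\ge0,
\end{equation}
where $\dv_Z$ is the divergence along the approximate tangent plane.

The next lemma is a weighted version of a standard barrier argument (compare White \cite{Whi}). For a symmetric matrix $B$, let $\tr_mB$ be the sum of its $m$ largest eigenvalues.

\begin{lemma}\label{barrier}
Let $\psi$ be smooth, and suppose that $\psi|_\Sigma$ has a local minimum at $y\in\Sigma$. Then
$$\tr_m\nabla^2\psi(y)\ge\langle\nabla W(y),\nabla\psi(y)\rangle-\ep|\nabla\psi(y)|.$$
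\end{lemma}

\begin{proof}
Adding $|x-y|^4$ to $\psi$, we may assume that the minimum is strict. Suppose that the conclusion fails. Then there is $r>0$ such that
$$q:=\tr_m\nabla^2\psi-\langle\nabla W,\nabla\psi\rangle+\ep|\nabla\psi|<0\quad\text{on }\overline B(y,2r),$$
and there is $\beta>\psi(y)$ such that $\psi>\beta$ on $\Sigma\cap\overline B(y,2r)\setminus B(y,r)$. Choose a smooth nonincreasing $\eta\ge0$ with $\eta(\psi(y))>0$ and $\eta=0$ on $[\beta,\infty)$. Choose $\zeta\in C_c^\infty(B(y,2r))$ with $\zeta=1$ on $B(y,r)$, and take $X=\zeta\,\eta(\psi)\nabla\psi$.

The integrand of \eqref{variation} vanishes on $\Sigma\setminus B(y,r)$. Since $\eta'\le0$, it is at most $\eta(\psi)q\rho$ on $\Sigma\cap B(y,r)$. The last function is nonpositive, and it is negative near $y\in\spt\|Z\|$. This contradicts \eqref{variation}.
\end{proof}

\begin{lemma}\label{content}
For every ball $B$,
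$$\limsup_{r\to0^+}\frac{\mu(\{d\le r\}\cap B)}{\omega_kr^k}\le\M_\mu(Z).$$
\end{lemma}

\begin{proof}
If $m=0$, then $\Sigma$ is discrete and the claim is clear. Let $m\ge1$. Applying \eqref{variation} to $\pm X/\rho$ gives
$$\Big|\int\dv_ZX\,d\|Z\|\Big|\le\int(|\nabla W|+\ep)|X|\,d\|Z\|.$$
So the integral varifold of $Z$ has locally bounded mean curvature. By the monotonicity formula (\cite{Sim}, Section 17), its density is at least one at every point of $\Sigma$, and $\|Z\|(B(y,r))\ge\kappa r^m$ for $r<1$, with $\kappa>0$ locally uniform in $y\in\Sigma$. Hence $\cH^m\llcorner\Sigma\le\|Z\|$, the set $\Sigma$ is countably $\cH^m$-rectifiable, and Theorem \ref{minkowski} applies to each compact subset of $\Sigma$.

Cover a neighborhood of $\overline B$ by finitely many closed cubes $Q$ from a grid whose faces are $\|Z\|$-null. Applying Theorem \ref{minkowski} to each $\Sigma\cap Q$ bounds the upper limit by $\sum_Q(\max_Q\rho)\,\|Z\|(Q)$. Now let the side of the cubes tend to zero.
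\end{proof}

\subsection{The tube estimate}

\begin{theorem}\label{tube}
Let $V(r)=\mu(\{d\le r\})$. Then $r\mapsto r^{-k}e^{-\ep r}V(r)$ is nonincreasing on $(0,\infty)$, and
\begin{equation}\label{absolute}
V(r)\le\omega_kr^ke^{\ep r}\,\M_\mu(Z).
\end{equation}
\end{theorem}

\begin{proof}
The function
$$g(x)=\frac{|x|^2-d(x)^2}{2}=\sup_{z\in\Sigma}\Big(\langle x,z\rangle-\frac{|z|^2}{2}\Big)$$
is convex. Where it is differentiable, $\nabla g(x)$ is the unique point of $\Sigma$ nearest to $x$. Let $\mathcal A$ be a Borel set of full measure on which Alexandrov's theorem holds for $g$. For $x\in\mathcal A$ write
$$y=\nabla g(x),\qquad v=x-y,\qquad D=\nabla^2g(x),$$
and let $\delta_1\ge\dots\ge\delta_n\ge0$ be the eigenvalues of $D$.

\smallskip
\noindent{\bf Step 1}: We show that
\begin{equation}\label{determinant}
\delta_1\cdots\delta_m\ge\exp\big(-\langle\nabla W(y),v\rangle-\ep|v|\big),
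\end{equation}
where the empty product is one. Fix $\eta>0$ and put $D_\eta=D+\eta I$. For $z\in\Sigma$ and all sufficiently small $w$,
$$\langle x+w,z\rangle-\frac{|z|^2}{2}\le g(x+w)\le\langle x,y\rangle-\frac{|y|^2}{2}+\langle y,w\rangle+\frac12\langle D_\eta w,w\rangle.$$
For $z$ near $y$ we may take $w=D_\eta^{-1}(z-y)$. The inequality becomes
$$\psi(z):=-\langle v,z-y\rangle+\frac12\big\langle(I-D_\eta^{-1})(z-y),z-y\big\rangle\ge0.$$
Thus $\psi|_\Sigma$ has a local minimum at $y$. By Lemma \ref{barrier} and the inequality $\log t\ge1-1/t$,
$$\sum_{i=1}^m\log(\delta_i+\eta)\ge\sum_{i=1}^m\Big(1-\frac1{\delta_i+\eta}\Big)\ge-\langle\nabla W(y),v\rangle-\ep|v|.$$
Letting $\eta\to0$ proves \eqref{determinant}.

\smallskip
\noindent{\bf Step 2}: For $0<t<1$, define on $\mathcal A$ the map
$$\Phi_t(x)=tx+(1-t)\nabla g(x)=y+tv.$$
It is injective, because $\nabla g$ is monotone. Since $t+(1-t)\delta_i\ge\max(t,\delta_i^{1-t})$, Step 1 gives
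$$\det\nabla\Phi_t(x)\ge t^k(\delta_1\cdots\delta_m)^{1-t}\ge t^k\exp\big(-(1-t)(\langle\nabla W(y),v\rangle+\ep|v|)\big).$$
The convexity of $W$ along the segment from $y$ to $x$ gives
$$W(x)-W(y+tv)\ge(1-t)\langle\nabla W(y),v\rangle.$$
The terms containing $\nabla W$ cancel, and we obtain
$$\rho(\Phi_t(x))\det\nabla\Phi_t(x)\ge t^ke^{-(1-t)\ep d(x)}\rho(x).$$
The area formula applies to $\Phi_t$, since it is approximately differentiable at every point of $\mathcal A$ (\cite{Fed}, 3.1.8 and 3.2.5). Therefore, for every Borel set $E\subset\mathcal A\cap\{d\le r\}$,
\begin{equation}\label{contraction}
\mu(\Phi_t(E))\ge t^ke^{-(1-t)\ep r}\mu(E),\qquad\Phi_t(E)\subset\{d\le tr\}.
\end{equation}

\smallskip
\noindent{\bf Step 3}: Taking $E=\mathcal A\cap\{d\le r\}$ gives $V(tr)\ge t^ke^{-(1-t)\ep r}V(r)$, which is the asserted monotonicity. If $E$ is bounded, then all the sets $\Phi_t(E)$ lie in one ball $B$. By \eqref{contraction} and Lemma \ref{content},
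$$\mu(E)\le e^{\ep r}\limsup_{t\to0^+}t^{-k}\mu(\{d\le tr\}\cap B)\le\omega_kr^ke^{\ep r}\,\M_\mu(Z).$$
Letting $E$ increase to $\mathcal A\cap\{d\le r\}$ proves \eqref{absolute}.
\end{proof}

\section{The Isoperimetric Inequality in Every Codimension}\label{isoperimetric}

\subsection{Proof of Theorem \ref{main}}

Since \eqref{small} is strict, it still holds with some $R'>R$ in place of $R$. Put $a'=k/R'+\ep$, so that $a'<a$. Take $\mu_j$ and $T_j$ from Lemma \ref{approximation}, with $\lambda=0$. Write $T_j=Z_j+\partial S_j$ as in Lemma \ref{existence}, for the measure $\mu_j$. It suffices to show that $Z_j=0$ for all large $j$, since then
$$\Fill_\mu(T)\le\liminf_{j\to\infty}\M_{\mu_j}(S_j)\le\frac1\ep\limsup_{j\to\infty}\M_{\mu_j}(T_j)\le\frac1\ep\,\M_\mu(T).$$
Suppose instead that $Z_j\ne0$ along a subsequence.

\smallskip
\noindent{\bf Step 1}: We construct sets of $\mu_j$-measure $s$ that grow slowly. Let $V_j(r)$ be the $\mu_j$-measure of the closed $r$-neighborhood of $\spt\|Z_j\|$. The function $V_j$ is nondecreasing and $r^{-k}e^{-\ep r}V_j(r)$ is nonincreasing, so $V_j$ is continuous on $(0,\infty)$. It tends to one at infinity. For large $j$, \eqref{absolute} gives
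$$V_j(R')\le\omega_k(R')^ke^{\ep R'}\M_{\mu_j}(T_j)<s.$$
Hence $V_j(r_j)=s$ for some $r_j>R'$. Let $E^j$ be the closed $r_j$-neighborhood of $\spt\|Z_j\|$. By Theorem \ref{tube}, for every $\delta>0$,
\begin{equation}\label{slow}
\mu_j(E^j)=s,\qquad\mu_j\big((E^j)_\delta\big)\le s\Big(1+\frac{\delta}{r_j}\Big)^ke^{\ep\delta}\le se^{a'\delta}.
\end{equation}

\smallskip
\noindent{\bf Step 2}: We compare this with the profile of $\mu$. Fix $a''\in(a',a)$. By Theorem \ref{concave}, there is $\eta>0$ such that $I_\mu\ge a''s$ on $[s-\eta,s+\eta]\subset(0,1)$. The function $u(t)=\mu((E^j)_t)$ is nondecreasing and satisfies $u'\ge I_\mu(u)$ almost everywhere on $\{0<u<1\}$. For large $j$ we have $|u(0)-s|\le\eta$, and so
$$\mu\big((E^j)_\delta\big)\ge\min\{\mu(E^j)+a''s\delta,\ s+\eta\}.$$
Since $\mu_j\to\mu$ in total variation, this and \eqref{slow} imply that
$$\min\{s+a''s\delta,\ s+\eta\}\le se^{a'\delta}\qquad\text{for every }\delta>0.$$
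This is false for small $\delta$, because $a'<a''$. \qed

\subsection{An example: affine subspaces}

\begin{example}\label{planes}
Let $\mu=\mu'\otimes\mu''$ be log-concave on $\R^k\times\R^{n-k}$, where $\mu''$ is Gaussian and $\mu'$ has density $\rho'$. Suppose that $\rho'>0$ on $B(z,r_0)$, where $0<r_0\le\infty$. Let $T$ be $\{z\}\times\R^{n-k}$ with multiplicity one. Then
\begin{equation}\label{lower}
\M_\mu(T)=\rho'(z),\qquad\Fill_\mu(T)\ge\int_0^{r_0}\min_{|x'-z|=r}\rho'(x')\,dr.
\end{equation}
In particular:
\begin{enumerate}
\item[(a)] Let $\mu'$ be uniform on $B(0,\sqrt{k+2})$, let $\mu''$ be standard, and let $z=0$. Then $\mu$ is isotropic, $\M_\mu(T)\le2^{-k}$, and $\Fill_\mu(T)\ge\sqrt{k+2}\,\M_\mu(T)$.
\item[(b)] Let $\mu=\gamma_A$ with $A=\operatorname{diag}(a_1,\dots,a_n)$, and let $z=Le_1$ with $L\ge0$. Then
$$\M_{\gamma_A}(T)=\frac{\sqrt{a_1\cdots a_k}}{(2\pi)^{k/2}}e^{-a_1L^2/2},\qquad\frac{\Fill_{\gamma_A}(T)}{\M_{\gamma_A}(T)}\ge\int_0^\infty e^{-a_1Lr-a_kr^2/2}\,dr.$$
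\end{enumerate}
\end{example}

\begin{proof}
Let $\partial S=T$. For almost every $x''$, the slice $S_{x''}$ is a $1$-chain with boundary $\pm[z]$. For almost every $r<r_0$, the chain $S_{x''}\llcorner B(z,r)$ has compact support, so the coefficients of its boundary sum to zero. Hence the slice of $S_{x''}$ by the sphere $\partial B(z,r)$ is nonzero and has mass at least one. The map $(x',x'')\mapsto(|x'-z|,x'')$ is $1$-Lipschitz, so the coarea formula gives \eqref{lower}. For (a), note that the ball contains $[-1,1]^k$. For (b), expand the quadratic form around $z$.
\end{proof}

\subsection{Proof of Theorem \ref{KLScodim}}

We use the bounds $\omega_k\le(2\pi e/k)^{k/2}$ and $4e\sqrt{2\pi e}<45$.

\smallskip
\noindent(1) Apply Theorem \ref{main} with $s=1/2$, $a=h_\mu$ and $\ep=h_\mu/2$. Then $R=2k/h_\mu$ and $\ep R=k$, so
$$\frac{\omega_kR^ke^{\ep R}}{s}\le2\Big(\frac{2e\sqrt{2\pi ek}}{h_\mu}\Big)^k<\Big(\frac{45\sqrt k}{h_\mu}\Big)^k.$$
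Thus \eqref{small} holds. The isotropic statement follows from Theorem \ref{KLS}, with $c=c_0/45$ and $C=2/c_0$.

\smallskip
\noindent(2) Put $\ell=\log(b^k/\M_\mu(T))\ge k\log200$. Take $s=e^{-\ell/4}<1/2$, $a=b\sqrt\ell/2$ and $\ep=a/2$. Then $\ep R=k$ and $R=4k/(b\sqrt\ell)\le4\sqrt k/b$. Since $200^{3/4}>45$,
$$\frac{s}{\omega_kR^ke^{\ep R}}\ge e^{-\ell/4}\Big(\frac b{45}\Big)^k>b^ke^{-\ell}=\M_\mu(T).$$
Theorem \ref{main} gives the claim.

\smallskip
\noindent(3) By scaling we may assume that $a_1=1$, so $\sigma=\M_{\gamma_A}(T)$. Fix $\delta\in(0,1)$ and take $s=\sigma^{1-\delta}$, $a=I_{\gamma_A}(s)/s$ and $\ep=(1-\delta)a$. By \eqref{gaussprofile},
$$a=(1+o(1))\sqrt{2(1-\delta)\log(1/\sigma)}.$$
Moreover, $R=k/(\delta a)\to0$ and $\ep R\le k/\delta$. So \eqref{small} holds once $\sigma$ is small in terms of $k$ and $\delta$ only. Since $\delta$ is arbitrary, the upper bound follows. In Example \ref{planes}(b), as $L\to\infty$, the integral is asymptotic to $1/(a_1L)$ and $\sqrt{2a_1\log(1/\sigma)}$ is asymptotic to $a_1L$. This proves sharpness. \qed

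\section{Filling Constants and the Spectrum of the Anisotropic Gaussian Measure}\label{gaussian}

\subsection{A random homotopy}

Write $\R^n=\R^l\times F$ and $x=(x',x'')$, where $l=0$ is allowed. In this subsection, $\mu$ is a smooth log-concave measure with density
\begin{equation}\label{product}
\rho(x)=\rho'(x')e^{-U(x'')},\qquad\lambda I\preceq\nabla^2U\preceq\Lambda I,\qquad0<\lambda\le\Lambda<\infty.
\end{equation}
Let $G$ be a standard Gaussian vector in $F$, and put $\rho_t(y)=\E\rho(y-\sqrt t\,G)$. Let $\nu_{t,y}$ be the probability measure on $F$ with density proportional to $\rho(y-\sqrt t\,g)e^{-|g|^2/2}$, and let $\bar g_{t,y}$ be its mean. The Hessian of its potential lies between $(1+\lambda t)I$ and $(1+\Lambda t)I$. The vector field
$$b_t(y)=-\tfrac12\nabla_F\log\rho_t(y)=\frac{\bar g_{t,y}}{2\sqrt t}$$
depends only on $y''$, and $\nabla_Fb_t=(I-\Cov\nu_{t,y})/(2t)$. The Brascamp--Lieb and Cram\'er--Rao inequalities place $\Cov\nu_{t,y}$ between $(1+\Lambda t)^{-1}I$ and $(1+\lambda t)^{-1}I$. Thus
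$$\frac{\lambda}{2(1+\lambda t)}I\preceq\nabla_Fb_t\preceq\frac\Lambda2I.$$
So $b_t$ generates a flow of diffeomorphisms $\Theta_t(x)=(x',\theta_t(x''))$ with $\Theta_0=\mathrm{id}$. This is the flow of \cite{KM}. From $\partial_t\rho_t+\dv(\rho_tb_t)=0$ and the lower bound on $\nabla_Fb_t$ we get
\begin{equation}\label{flow}
\rho_t(\Theta_t(x))\det\nabla\Theta_t(x)=\rho(x),\qquad\|(\nabla\theta_t)^{-1}\|\le(1+\lambda t)^{-1/2}.
\end{equation}

\begin{proposition}\label{homotopy}
Assume \eqref{product}. If $l=0$, then $K_k(\mu)\le\sqrt{\pi/(2\lambda)}$. If $l=k-1$, then $K_k(\mu)\le\pi/\sqrt{2\lambda}$.
\end{proposition}

\begin{proof}
Let $T$ be a cycle of codimension $k$ with $\M_\mu(T)<\infty$. For $g\in F$ and $\tau\ge0$, put
$$\Psi^g(\tau,x)=\Theta_{\tau^2}(x)-\tau g,\qquad c(\tau)=(1+\lambda\tau^2)^{-1/2}.$$
The map $\Psi^g$ is locally Lipschitz, and it is proper on $[0,\tau_0]\times\R^n$ for each $\tau_0$. Define
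$$S^g=\Psi^g_\#([0,\tau_0]\times T),\qquad T^g=\Psi^g(\tau_0,\cdot)_\#T.$$
Then $\partial S^g=T^g-T$.

\smallskip
\noindent{\bf Step 1}: We compute the expected masses. Let $P$ be the tangent plane of $T$ at $x$, and let $N=P^\perp$. Put $y=\Theta_{\tau^2}(x)$ and $L=(\nabla\Theta_{\tau^2}(x))^{-\mathsf T}$. The image of $P$ has normal space $LN$; let $\Pi$ be the orthogonal projection onto $LN$. If $J=J(\tau,x)$ is the $k$-dimensional Jacobian of $L|_N$, then the Jacobian of $\nabla\Theta_{\tau^2}|_P$ equals $J\det\nabla\Theta_{\tau^2}$. Also $\partial_\tau\Psi^g=\bar g_{\tau^2,y}-g$. By the area formula,
$$\M_\mu(S^g)\le\int_0^{\tau_0}\!\!\int\rho(y-\tau g)\,J\det\nabla\Theta_{\tau^2}\,\big|\Pi(g-\bar g_{\tau^2,y})\big|\,d\|T\|(x)\,d\tau.$$
When we average over $g=G$, the factor $\rho(y-\tau g)$ turns the law of $G$ into $\rho_{\tau^2}(y)\nu_{\tau^2,y}$. By \eqref{flow} and Theorem \ref{harge},
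\begin{equation}\label{expected}
\E\,\M_\mu(S^G)\le\int\Big(\int_0^\infty c\,J\;\E|\Pi G|\,d\tau\Big)\rho\,d\|T\|,\qquad\E\,\M_\mu(T^G)=\int J(\tau_0,\cdot)\,\rho\,d\|T\|.
\end{equation}
Denote the inner integral by $\mathcal K(x)$. We estimate it by substituting $c=\cos\vartheta$, so that $d\tau=\lambda^{-1/2}c^{-2}\,d\vartheta$.

\smallskip
\noindent{\bf Step 2}: Let $l=0$. Then $J\le c^k$ by \eqref{flow}, and $\Pi G$ is a standard Gaussian vector in dimension $k$. Hence
$$\mathcal K(x)\le\frac{\sqrt2\,\Gamma(\frac{k+1}2)}{\Gamma(\frac k2)}\cdot\frac1{\sqrt\lambda}\int_0^{\pi/2}\cos^{k-1}\vartheta\,d\vartheta=\sqrt{\frac{\pi}{2\lambda}}.$$

\smallskip
\noindent{\bf Step 3}: Let $l=k-1$. Define symmetric operators $Q$ and $B$ on $N$ by
$$\langle Qu,u\rangle=|u''|^2,\qquad\langle Bu,u\rangle=|(Lu)''|^2.$$
Then $0\preceq B\preceq c^2Q$ by \eqref{flow}, and $|Lu|^2=\langle(I-Q+B)u,u\rangle$. Since $\dim N=k>l$, we have $N\cap F\ne\{0\}$. So the eigenvalues of $Q$ are $1$ and $q_1,\dots,q_{k-1}\in[0,1]$. With $q=\sum_iq_i$,
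$$J=\sqrt{\det(I-Q+B)}\le c\prod_{i=1}^{k-1}\sqrt{1-q_i\sin^2\vartheta}\le c\,e^{-(q/2)\sin^2\vartheta}\le\frac{c}{1+\frac q2\sin^2\vartheta}.$$
Since $I-Q+B\preceq I$, we also have
$$\E|\Pi G|^2=\tr\big[(I-Q+B)^{-1}B\big]=k-\tr\big[(I-Q+B)^{-1}(I-Q)\big]\le\tr Q=1+q.$$
Therefore,
$$\mathcal K(x)\le\sqrt{\frac{1+q}{\lambda}}\int_0^{\pi/2}\frac{d\vartheta}{1+\frac q2\sin^2\vartheta}=\frac{\pi}{2\sqrt\lambda}\sqrt{\frac{1+q}{1+q/2}}\le\frac{\pi}{\sqrt{2\lambda}}.$$

\smallskip
\noindent{\bf Step 4}: Let $K$ be the bound for $\mathcal K$ from Step 2 or Step 3, and let $c=c(\tau_0)$. In both cases $J(\tau_0,\cdot)\le c$. By \eqref{expected}, there is $g$ with
$$\M_\mu(S^g)+c^{-1/2}\M_\mu(T^g)\le(K+c^{1/2})\,\M_\mu(T).$$
As $\tau_0\to\infty$ we have $c\to0$, and hence $\M_\mu(T^g)\to0$. By compactness, a subsequence of $-S^g$ converges to a chain $S$ with $\partial S=T$ and $\M_\mu(S)\le K\,\M_\mu(T)$.
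\end{proof}

\subsection{Proof of Theorem \ref{spectrum}}

We begin with (2). After a rotation, $A=\operatorname{diag}(a_1,\dots,a_n)$. Then $\gamma_A$ has the form \eqref{product} with $l=k-1$ and $\lambda=a_k$, so Proposition \ref{homotopy} gives the upper bound. Example \ref{planes}(b) with $L=0$ gives
$$K_k(\gamma_A)\ge\int_0^\infty e^{-a_kr^2/2}\,dr=\sqrt{\frac{\pi}{2a_k}}.$$

For (1), apply Proposition \ref{homotopy} with $l=0$ to the measures and cycles of Lemma \ref{approximation}, and pass to the limit. If $\mu=\gamma_A$ and $a_1=a_k=\lambda$, the lower bound in (2) shows that equality holds. \qed

\end{document}
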